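\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\NS}{\mathcal{NS}}
\newcommand{\MIP}{\mathrm{MIP}^{\mathrm{ns}}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\EXP}{\mathrm{EXP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ns}[1]{\|#1\|_{\mathrm{NS}}}
\newcommand{\dns}[1]{\|#1\|_{\mathrm{DNS}}}

\begin{document}

\title{Multi-round non-signalling proofs via mixed norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine the power of interactive proofs with a fixed number of non-signalling provers and polynomially many rounds. Using a description of non-signalling strategies by an iterated $\ell_\infty(\ell_1)$ norm, we show that two provers recognize exactly $\PSPACE$, which answers a question of Ito. In contrast, we show that three provers already recognize all of $\EXP$, with perfect completeness and exponentially small soundness error.
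\end{abstract}

\maketitle

\section{Introduction}

Whatever resources several isolated parties may share, they cannot use them to send messages. This \emph{non-signalling principle} is usually studied in Bell experiments, where each party is questioned once. It applies equally when the parties are questioned repeatedly, as they are in a multi-prover interactive proof.

Suppose that $k$ provers are questioned during $r$ rounds, and that in each round every prover receives an input in $[N]=\{1,\dots,N\}$ and returns an output in $[K]$. Their strategy is a tensor of conditional probabilities
$$P=\{P(\mathbf a^1,\dots,\mathbf a^k|\mathbf x^1,\dots,\mathbf x^k)\}\in\R^{(NK)^{kr}},$$
where $\mathbf x^j\in[N]^r$ and $\mathbf a^j\in[K]^r$ are the inputs and outputs of prover $j$. We say that $P$ is \emph{non-signalling}, and write $P\in\NS$, if for all $0\le r_1,\dots,r_k\le r$ the marginal
\begin{equation}\label{eq:ns}
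P(\mathbf a^1_{\le r_1},\dots,\mathbf a^k_{\le r_k}|\mathbf x^1,\dots,\mathbf x^k)\quad\text{depends on the inputs only through}\quad \mathbf x^1_{\le r_1},\dots,\mathbf x^k_{\le r_k}.
\end{equation}
Thus no signal goes from one prover to another, or from the future to the past. These are the usual time-ordered conditions (see for instance \cite{AT}). They hold for all classical and quantum strategies of isolated provers.

A verifier questions the provers, possibly adaptively, and then accepts or rejects. His acceptance probability is $\langle G,P\rangle$ for a certain tensor $G$ with non-negative entries, called a \emph{game}. Its non-signalling value is
$$\omega_{\NS}(G)=\max_{P\in\NS}\langle G,P\rangle.$$
Following \cite{Ito}, a language belongs to $\MIP(k,r)$ if there is a polynomial-time verifier with $k$ provers and $r$ rounds for which this value is at least $\mathsf c$ on the instances in the language and at most $\mathsf s$ on the others. Here $\mathsf c$ and $\mathsf s$ are computable in polynomial time and $\mathsf c-\mathsf s\ge1/\poly(n)$, where $n$ is the length of the instance. Since $\omega_{\NS}(G)$ is the value of a linear program of exponential size, all these classes are contained in $\EXP$.

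The case of one round has received most of the attention. Ito, Kobayashi and Matsumoto \cite{IKM} proved that $\PSPACE\subseteq\MIP(2,1)$, and Ito \cite{Ito} proved the opposite inclusion. Kalai, Raz and Rothblum \cite{KRR} showed that polynomially many provers reach $\EXP$. A constant number of queries is obtained in \cite{CMS}, with questions of exponential length. Holden and Kalai \cite{HK} showed that $O(\sqrt{\log n})$ provers remain in $\PSPACE$ if the errors are negligible.

The aim of this work is to treat polynomially many rounds. Ito asked whether his upper bound extends to this case \cite[Section 5]{Ito}, and he pointed out that his proof fails already for two rounds with adaptive questions. Our starting point is the work of Amr, Palazuelos and Villanueva \cite{APV} on Bell inequality violations. For $k=2$ and $r=1$ they considered the norm
\begin{equation}\label{eq:apv}
\ns R=\max\Big\{\max_x\sum_a\max_y\sum_b|R(a,b|x,y)|,\ \max_y\sum_b\max_x\sum_a|R(a,b|x,y)|\Big\}
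\end{equation}
and showed that the non-signalling value of a game is its dual norm $\dns G$. We extend this norm to all $k$ and $r$ by alternating $kr$ maxima with $kr$ sums, where each maximum also chooses the prover to be questioned next (Definition \ref{def:norm}). For two provers the duality persists.

\begin{theorem}\label{thm:dual}
For every game $G$ with two provers and any number of rounds,
$$\omega_{\NS}(G)=\dns G.$$
\end{theorem}

The proof iterates a completion argument of Ito \cite[Claim 1]{Ito}, who anticipated that this step would extend to many rounds. The advantage of the norm is that it can be made smooth by replacing every $\ell_\infty$ with an $\ell_p$. The gradient of the smooth norm is stable enough for the multiplicative increments of Luby and Nisan \cite{LN} and Young \cite{Young} to apply, and the cost is only polynomial in the number of alternations. This answers Ito's question.

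\begin{theorem}\label{thm:two}
$\MIP(2,\poly)=\PSPACE$.
\end{theorem}

One might expect the same bound for every fixed number of provers. Our last result shows that a single additional prover gives the largest possible class.

\begin{theorem}\label{thm:three}
For every $k\ge3$,
$$\MIP(k,\poly)=\EXP.$$
Moreover, every language in $\EXP$ has a three-prover system with $\mathsf c=1$ and $\mathsf s=2^{-n}$ in which the verifier chooses all his questions in advance.
\end{theorem}

To our knowledge, this is the first non-signalling proof system for $\EXP$ with a polynomial-time verifier and a bounded number of provers. As the definition of the class allows, our honest provers use non-signalling correlations, whereas those of \cite{KRR} are classical. We do not know whether Theorem \ref{thm:three} holds with classical honest provers.

Like the norm, the proof of Theorem \ref{thm:three} involves adaptive questioning. The number $\ns R$ is the largest mass of $|R|$ that can be collected by questioning the provers adaptively. Hence the identity $\ns P=1$, valid for every $P\in\NS$, is a statement about all interrogators, including those of unbounded computational power. We let such an interrogator play the opponent in the refereed game for $\EXP$ of Feige and Kilian \cite{FK}, where he finds a false step of a computation by binary search. His questions are split into random shares between two provers, and a third prover is checked against each of the two separately. In each check, the binary search cannot be distinguished from the random questions of the actual verifier. For these checks we adapt the proofs on secret-shared data of \cite{CB,BBCGI}.

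The paper is arranged as follows. Section \ref{sec:pre} fixes the notation and collects some elementary facts. In Section \ref{sec:norm} we define the norm and prove Theorem \ref{thm:dual}. In Section \ref{sec:two} we approximate the dual norm in small space and deduce Theorem \ref{thm:two}. Finally, Section \ref{sec:three} contains the proof of Theorem \ref{thm:three}.

\section{Preliminaries}\label{sec:pre}

We assume $N,K\ge2$ and write $d=kr$. A \emph{word} is a sequence of at most $r$ pairs $(x,a)\in[N]\times[K]$. A \emph{history} $u$ consists of one word for each prover, and its length is the total number of pairs in it. We denote by $\emptyset$ the empty history, and by $\Omega$ the set of \emph{complete} histories, those of length $d$. Strategies and games are elements of $\R^\Omega$, and inequalities between tensors are understood entrywise.

A \emph{query} at $u$ is a pair $\tau=(j,x)$ such that $x\in[N]$ and the word of prover $j$ has fewer than $r$ pairs. We write $E(u)$ for the set of queries at $u$, and $u\tau a$ for the history obtained by appending $(x,a)$ to that word. By taking marginals, (\ref{eq:ns}) can be restated as follows: a non-negative $P\in\R^\Omega$ is in $\NS$ if and only if it extends to a function on all histories with
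\begin{equation}\label{eq:harm}
P(\emptyset)=1\qquad\text{and}\qquad\sum_aP(u\tau a)=P(u)\quad\text{for every $u$ and every }\tau\in E(u).
\end{equation}

An \emph{interrogator} tosses some coins and then chooses the inputs of each round as a function of the coins and of the outputs of the earlier rounds. No bound is placed on his computational power. Once the coins are fixed, we call $v\in\Omega$ \emph{compatible} if its inputs are the ones he would choose on seeing its outputs. A compatible history $v$ occurs with probability $P(v)$, and these numbers add up to one by (\ref{eq:harm}). Averaging over the coins,
\begin{equation}\label{eq:law}
\mathbb P[v\text{ occurs}]=\mathbb P[v\text{ is compatible}]\cdot P(v).
\end{equation}
A verifier is a polynomial-time interrogator who finally accepts or rejects. The entry $G(v)$ of his game is the probability, over the coins, that $v$ is compatible and accepted. It can be computed in polynomial space by running through the coins.

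In a concrete protocol the sets of inputs and outputs may depend on the prover and the round. We encode them in $[N]$ and $[K]$, and read every invalid code as a fixed valid one.

\begin{lemma}\label{lem:basic}
Let $P\in\NS$.
\begin{enumerate}
\item[(a)] Let $k=3$, and suppose that the inputs which an interrogator gives to two of the provers depend only on his coins. Then, given the coins, the outputs of these two provers are distributed according to the marginal of $P$ for those inputs, however the third prover is questioned.
\item[(b)] Conditioned on any history of the first rounds which has positive probability, the strategy in the remaining rounds is non-signalling.
\item[(c)] For every $v\in\Omega$ with $P(v)>0$ and every $\mathbf x\in[N]^k$, let $Q(\cdot|v,\mathbf x)$ be a probability distribution on $[K]^k$. Suppose that its marginal on each set $S$ of provers depends only on the words $v_S$ and the inputs $\mathbf x_S$ of those provers. Then $P$, followed by one more round played according to $Q$, is non-signalling.
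\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix the coins and two words $u_1,u_2$ of $r$ pairs with the prescribed inputs. Then $(u_1,u_2,u_3)$ is compatible exactly when each input in $u_3$ is a given function of the earlier outputs in $u_3$. We sum $P(u_1,u_2,u_3)$ over these outputs, from the last to the first. By (\ref{eq:harm}) the result is $P(u_1,u_2,\emptyset)$.

(b) If $u$ is the given history, the function $u'\mapsto P(uu')/P(u)$ satisfies (\ref{eq:harm}).

(c) Let $u$ be a history of the longer interaction, let $S$ be the set of provers whose word has $r+1$ pairs, and let $u'$ be obtained by deleting their last pairs $(\mathbf x_S,\mathbf a_S)$. Define
$$P'(u)=P(u')\,Q_S(\mathbf a_S|u'_S,\mathbf x_S),$$
where $Q_S$ denotes the marginal, and $P'(u)=0$ if $P(u')=0$. This makes sense because every $u'$ with $P(u')>0$ extends to some $v\in\Omega$ with $P(v)>0$. For a query to a prover with fewer than $r$ pairs the second factor does not change, and (\ref{eq:harm}) is inherited from $P$. For a query to a prover $j$ with exactly $r$ pairs the first factor does not change, and $\sum_{a_j}Q_{S\cup\{j\}}=Q_S$.
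\end{proof}

\section{The non-signalling norm for several rounds}\label{sec:norm}

\begin{definition}\label{def:norm}
Given $R\in\R^\Omega$, define $\overline R$ on all histories by
$$\overline R(v)=|R(v)|\quad(v\in\Omega),\qquad\qquad\overline R(u)=\max_{\tau\in E(u)}\sum_a\overline R(u\tau a)\quad(u\notin\Omega).$$
The non-signalling norm and its dual norm are
$$\ns R=\overline R(\emptyset),\qquad\qquad\dns G=\max\{|\langle G,R\rangle|:\ns R\le1\}.$$
\end{definition}

For $k=2$ and $r=1$ we recover (\ref{eq:apv}). It is immediate that $\ns\cdot$ is a norm, that $\ns R\ge\max_v|R(v)|$, and that the constant tensor $1$ has norm $K^d$. If $G\ge0$, the maximum defining $\dns G$ is attained at some $R\ge0$. Moreover, if $P\in\NS$, then $\overline P$ is the extension in (\ref{eq:harm}), so $\ns P=1$.

\begin{proposition}\label{prop:complete}
Let $k=2$, and let $R\ge0$ satisfy $\ns R\le1$. Then there exists $P\in\NS$ with $R\le P$.
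\end{proposition}

\begin{proof}
We construct $P\ge\overline R$ by induction on the length, starting with $P(\emptyset)=1$. Suppose that $P$ has been defined up to length $l$ and that (\ref{eq:harm}) holds at the histories of length less than $l$. We split the histories of length $l+1$ into groups, putting together those which differ only in the last outputs of their non-empty words. We write $u_1xa$ for the word $u_1$ followed by $(x,a)$.

Consider first a group $\{(u_1xa,\emptyset)\}_a$. We have
$$\sum_a\overline R(u_1xa,\emptyset)\le\overline R(u_1,\emptyset)\le P(u_1,\emptyset).$$
We let $P=\overline R$ on the group and then increase the entry with $a=1$ until the sum equals $P(u_1,\emptyset)$. Groups in which the first word is empty are treated in the same way.

Any other group has the form $\{(u_1xa,u_2yb)\}_{a,b}$. Write $M_{ab}=\overline R(u_1xa,u_2yb)$ and
$$s_a=P(u_1xa,u_2)-\sum_bM_{ab},\qquad\qquad t_b=P(u_1,u_2yb)-\sum_aM_{ab}.$$
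These numbers are non-negative, because $P\ge\overline R$ at length $l$. By (\ref{eq:harm}) at the history $(u_1,u_2)$, which has length $l-1$,
$$\sum_as_a=\sum_bt_b=P(u_1,u_2)-\sum_{a,b}M_{ab}=:\Delta.$$
We define $P(u_1xa,u_2yb)=M_{ab}+s_at_b/\Delta$, omitting the last term if $\Delta=0$. The sums over $b$ and over $a$ are then $P(u_1xa,u_2)$ and $P(u_1,u_2yb)$ respectively.

Each identity (\ref{eq:harm}) at a history of length $l$ is one of the identities just verified. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
Since $\ns P=1$ for $P\in\NS$, we have $\omega_{\NS}(G)\le\dns G$. Conversely, take $R\ge0$ with $\ns R\le1$ and $\langle G,R\rangle=\dns G$. Proposition \ref{prop:complete} gives $P\in\NS$ with $R\le P$, and $\langle G,R\rangle\le\langle G,P\rangle$ because $G\ge0$.
\end{proof}

\begin{remark}\label{rem:anti}
Theorem \ref{thm:dual} fails for three provers, because inputs which the verifier never asks can restrict the value (see \cite{LW,HY}). In the anticorrelation game, two random provers out of three receive the input $1$ and must output different bits, while the other receives $0$. Looking at the inputs $(1,1,1)$ shows that $\omega_{\NS}(G)\le2/3$. Now let $R$ equal $1/2$ on the winning histories in which the prover with input $0$ outputs $0$, and let it vanish elsewhere. Then $\ns R=\langle G,R\rangle=1$.
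\end{remark}

\section{The upper bound for two provers}\label{sec:two}

In this section we show that the dual norm can be approximated in small space. The number of provers is arbitrary until the final proof.

Fix $\delta\le1/5$ with $1/\delta\in\mathbb N$, and put
$$p=\frac{d\lceil\log_2(kN)\rceil}{\delta},\qquad\alpha=\frac{\delta}{pd},\qquad M=\frac{2\lceil\log_2(K^d/\delta)\rceil}{\alpha\delta}.$$
For $R\in\R^\Omega$ with strictly positive entries, let $U_v(R)=R(v)$ if $v\in\Omega$. For the other histories let
\begin{equation}\label{eq:U}
U_{u,\tau}=\sum_aU_{u\tau a},\qquad\qquad U_u=\Big(\sum_{\tau\in E(u)}U_{u,\tau}^{\,p}\Big)^{1/p}.
\end{equation}
We write $U=U_\emptyset$. By induction, all these functions of $R$ are smooth, convex, non-decreasing and homogeneous of degree one. A \emph{path} to $v\in\Omega$ is a sequence $\emptyset=u_0,u_1,\dots,u_d=v$ with $u_{l+1}=u_l\tau_la_l$. There are at most $k^d$ of them, and the chain rule gives
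\begin{equation}\label{eq:grad}
\partial_vU=\sum_{\text{paths to }v}\ \prod_{l=0}^{d-1}\Big(\frac{U_{u_l,\tau_l}}{U_{u_l}}\Big)^{p-1}.
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $R$ have strictly positive entries. Then:
\begin{enumerate}
\item[(a)] $\ns R\le U(R)\le e^\delta\ns R$.
\item[(b)] $\langle\nabla U(R),Q\rangle\le e^\delta\ns Q$ for every $Q\ge0$.
\item[(c)] If $R\le R'\le(1+\alpha)R$, then $U(R')-U(R)\le e^\delta\langle\nabla U(R),R'-R\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|E(u)|\le kN$, replacing a maximum by an $\ell_p$ norm costs a factor between $1$ and $(kN)^{1/p}$. This happens at $d$ levels and $(kN)^{d/p}\le e^\delta$, which proves (a).

By convexity and (a), for every $s>0$,
$$s\langle\nabla U(R),Q\rangle\le U(R+sQ)\le e^\delta\big(\ns R+s\ns Q\big).$$
Dividing by $s$ and letting $s\to\infty$ proves (b).

In passing from $R$ to $R'$, the numerators in (\ref{eq:grad}) grow by a factor of at most $1+\alpha$ and the denominators do not decrease. Hence $\nabla U(R')\le(1+\alpha)^{pd}\nabla U(R)\le e^\delta\nabla U(R)$. Convexity gives $U(R')-U(R)\le\langle\nabla U(R'),R'-R\rangle$, and (c) follows.
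\end{proof}

Let $G\ge0$ and $\theta>0$. We start from the constant tensor $R_0=\delta K^{-d}$. For $0\le t<M$, we obtain $R_{t+1}$ from $R_t$ by multiplying by $1+\alpha$ the entries in a set $I_t$, which may be any set such that
\begin{equation}\label{eq:I}
\{v:\theta\,\partial_vU(R_t)\le e^{2\delta}G(v)\}\subseteq I_t\subseteq\{v:\theta\,\partial_vU(R_t)\le e^{3\delta}G(v)\}.
\end{equation}

\begin{lemma}\label{lem:iter}
If $\dns G\ge\theta$, then $\max_vR_M(v)\ge1$. Conversely, if $\max_vR_M(v)\ge1$, then $\dns G\ge(1-5\delta)\theta$.
\end{lemma}

\begin{proof}
Suppose that $\dns G\ge\theta$, and take $Q\ge0$ with $\ns Q\le1$ and $\langle G,Q\rangle=\theta$. Then $\mu(v)=G(v)Q(v)/\theta$ is a probability distribution on $\Omega$. By (\ref{eq:I}) and Lemma \ref{lem:smooth}(b),
$$\mu(\Omega\setminus I_t)\le e^{-2\delta}\langle\nabla U(R_t),Q\rangle\le e^{-\delta}\le1-\delta/2.$$
Summing over $t$, we find some $v$ which belongs to at least $M\delta/2$ of the sets $I_t$. Since $(1+\alpha)^{1/\alpha}\ge2$, we get $R_M(v)\ge\delta K^{-d}(1+\alpha)^{M\delta/2}\ge1$.

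For the converse, Lemma \ref{lem:smooth}(c) and (\ref{eq:I}) give
$$\theta\big(U(R_{t+1})-U(R_t)\big)\le e^{4\delta}\langle G,R_{t+1}-R_t\rangle.$$
We sum over $t$ and use that $U(R_0)\le e^\delta\delta$ and $U(R_M)\ge\ns{R_M}\ge1$. This yields
$$\langle G,R_M\rangle\ge\theta e^{-4\delta}\big(\ns{R_M}-e^\delta\delta\big)\ge(1-5\delta)\,\theta\,\ns{R_M},$$
as required.
\end{proof}

\begin{proposition}\label{prop:space}
Suppose that $\theta>0$ and the entries of $G\ge0$ are rational numbers of at most $B$ bits, and that the entries are given by an oracle. There is a deterministic algorithm which accepts if $\dns G\ge\theta$, rejects if $\dns G<(1-5\delta)\theta$, and uses space polynomial in $d$, $\log(NK)$, $1/\delta$ and $B$.
\end{proposition}

\begin{proof}
The numbers $p$, $1/\alpha$ and $M$ are polynomial in these parameters. We describe a recursive procedure which decides whether $v\in I_t$. An entry of $R_t$ equals $\delta K^{-d}(1+\alpha)^m$, where $m$ is the number of sets among $I_0,\dots,I_{t-1}$ which contain its index. So it can be recomputed by recursive calls whenever it is needed.

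We evaluate (\ref{eq:U}) depth first, keeping two running sums at each of the $d$ levels. We round the entries of $R_t$ and the $p$-th roots to within a factor $e^{\pm\varepsilon}$. By monotonicity and homogeneity, every $U_u$ and $U_{u,\tau}$ is obtained within a factor $e^{\pm(d+1)\varepsilon}$. We then evaluate (\ref{eq:grad}) one path at a time, rounding each term in the same way. Taking $\varepsilon=\delta/(8pd(d+1)+4)$, we obtain a number $g$ within a factor $e^{\pm\delta/4}$ of $\partial_vU(R_t)$. All the numbers involved lie between $2^{-\poly}$ and $2^{\poly}$, so fixed-point arithmetic with polynomially many bits suffices.

Fix a rational number $\kappa\in[e^{9\delta/4},e^{11\delta/4}]$ of polynomial length, and declare that $v\in I_t$ if $\theta g\le\kappa G(v)$. Then (\ref{eq:I}) holds. The recursion has depth at most $M$ and each call uses polynomial space. Finally, we run through $v\in\Omega$ and accept if some $R_M(v)\ge1$. Correctness follows from Lemma \ref{lem:iter}.
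\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $G$ be the game of a two-prover verifier on a given instance. The quantities $d$, $\log(NK)$ and $B$ are polynomial in $n$, and the entries of $G$ are computable in polynomial space. By Theorem \ref{thm:dual}, $\omega_{\NS}(G)=\dns G$. Proposition \ref{prop:space}, with $\theta=\mathsf c$ and an inverse polynomial $\delta<(\mathsf c-\mathsf s)/5$, therefore decides the language in polynomial space. The opposite inclusion holds because $\PSPACE\subseteq\MIP(2,1)$ \cite{IKM}.
\end{proof}

\begin{remark}
The error in Proposition \ref{prop:space} is multiplicative. Hence the upper bound remains true whenever $\mathsf c\ge(1+1/\poly(n))\,\mathsf s$, even if $\mathsf c$ is exponentially small.
\end{remark}

\section{The lower bound for three provers}\label{sec:three}

Throughout this section we fix a language $L\in\EXP$ and an instance $\mathsf w$ of length $n$. All polynomial-time computations have access to $\mathsf w$. We begin by encoding the computation in a long sequence of polynomials. This is a standard arithmetization, in the style of \cite{LFKN,TV,GKR}, and we include the proof for completeness.

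\begin{lemma}\label{lem:arith}
There are integers $m,q,D,\ell\le\poly(n)$, a field $\F$ of characteristic two, and polynomials $f_0,\dots,f_T$ on $\F^m$ of total degree at most $D$, where $T=2^{\ell-2}$, with the following properties.
\begin{enumerate}
\item[(a)] $2T(qD+2)+q\le|\F|\le2^{\poly(n)}$. The integers and the field can be computed in polynomial time.
\item[(b)] $f_0=0$. Moreover, $f_T=0$ if $\mathsf w\in L$, and $f_T=1$ otherwise.
\item[(c)] There are polynomial-time computable maps $\beta_1,\dots,\beta_q:\F^m\to\F^m$ and $\Gamma$ such that, for all $t<T$ and $z\in\F^m$,
$$f_{t+1}(z)=\Gamma\big(t,z,f_t(\beta_1(z)),\dots,f_t(\beta_q(z))\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The tableau of an exponential-time machine for $L$ gives a circuit with layers $0,\dots,2^\mu$, where $\mu\le\poly(n)$, and with the gates of each layer indexed by $\{0,1\}^\mu$. The gates of layer $0$ have value $0$. Every other gate applies a Boolean function, possibly constant, to two gates of the preceding layer. The function and the two predecessors can be computed in polynomial time. All gates of the last layer have value $0$ if $\mathsf w\in L$, and value $1$ otherwise.

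By the Cook--Levin construction, given $l<2^\mu$ we can write in polynomial time a $3$-CNF formula in $\nu$ variables $y=(g_0,g_1,g_2,e_1,e_2,y')$ with the following property. If gate $g_0$ of layer $l+1$ has predecessors $g_1,g_2$ and maps the bits $(e_1,e_2)$ to $1$, then exactly one $y'$ satisfies the formula. Otherwise none does. Adding variables forced to be zero, we may assume that $\nu$ does not depend on $l$ and that $\nu+1$ is a power of two. Let $\varphi_l(y)$ be the product of the polynomials of degree at most three which represent the clauses.

In characteristic two, the polynomial $\chi(g,g')=\prod_i(1+g_i+g'_i)$ is the indicator of equality on Boolean vectors. Let $V_l(z')$ be the sum of $\chi(z',g)$ over the gates $g$ of layer $l$ with value $1$. This is the multilinear extension of the layer. Put $m=\mu+\nu$, $z=(z',y)$ and $T=(\nu+1)2^\mu$. For $t=(\nu+1)l$ define $f_t(z)=V_l(z')$ and, if $t<T$,
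$$f_{t+1}(z)=\varphi_l(y)\,\chi(z',g_0)\,\chi\big(e_1,V_l(g_1)\big)\,\chi\big(e_2,V_l(g_2)\big).$$
For $1\le i\le\nu$, let $f_{t+1+i}$ be the sum of $f_{t+i}$ over $y_i\in\{0,1\}$. After these $\nu$ summations we arrive at $V_{l+1}(z')$, so the definitions are consistent.

Property (b) is clear. Property (c) holds with $q=2\nu+2$: the points $\beta_i(z)$ are $(g_1,0)$, $(g_2,0)$ and those obtained from $z$ by setting one coordinate of $y$ to $0$ or $1$. The degrees have a polynomial bound which does not depend on the field. We can therefore choose $\F$ last, and construct it in polynomial time \cite{Shoup}.
\end{proof}

We identify the integers $0,\dots,|\F|-1$ with the elements of $\F$ through their binary expansions, and we put $f_t=0$ for $t>T$. Order, successors and midpoints will refer to the integers, while the sums of questions and answers below are taken in $\F$.

\begin{lemma}\label{lem:quad}
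There are $s,s'\le\poly(n)$ with the following property. Given $z\in\F^m$, one can write in polynomial time a map $\Psi_z:\F^s\to\F^{s'}$, whose coordinates are polynomials of degree at most two, such that the equation
$$\Psi_z(t,t',w,w_1,\dots,w_q,\eta)=0$$
has a solution $\eta\in\F^{s-q-3}$ if and only if the following implication is true:
\begin{equation}\label{eq:step}
t<T\text{ and $t'$ is the successor of }t\quad\Longrightarrow\quad w=\Gamma(t,z,w_1,\dots,w_q).
\end{equation}
\end{lemma}

\begin{proof}
Take a Boolean circuit of polynomial size which decides (\ref{eq:step}) from the bits of $z,t,t',w,w_1,\dots,w_q$, and let $\eta$ list the values of its wires. We impose the equations $\eta_i^2=\eta_i$, one quadratic equation for each gate, the linear equations which express each field element in terms of its bits, and the equation which sets the output to $1$.
\end{proof}

\textbf{The protocol:}

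We call the provers Alice, Bob and Charlie. There are $\ell+1$ rounds, and all the choices of the verifier are uniform and independent.

In round $h\le\ell$, the verifier sends $x_h\in\F$ to Alice, $y_h\in\F$ to Bob and $z_h\in\F^m$ to Charlie. They answer $a_h,b_h,c_h\in\F$ respectively. The first two rounds are special. In them only $z_h$ is random, and the other inputs and outputs have a single possible value:
$$(x_1,y_1)=(0,0),\qquad(x_2,y_2)=(T,0),\qquad a_h=b_h=c_h=0\quad(h=1,2).$$
We put $t_h=x_h+y_h$, and we say that round $h$ is \emph{correct} if
\begin{equation}\label{eq:correct}
a_h+b_h+c_h=f_{t_h}(z_h).
\end{equation}
By Lemma \ref{lem:arith}(b), round $1$ is always correct, and round $2$ is correct if and only if $\mathsf w\in L$.

A \emph{label} is a tuple $(i,j,z,\gamma)$, where $i,j\in[\ell]$ are distinct, $z\in\F^m$, and $\gamma:\F\to\F^m$ is a curve of degree at most $q$ with $\gamma(l)=\beta_l(z)$ for $l=1,\dots,q$. In the last round the verifier chooses distinct $i,j\in[\ell]$, together with
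$$\lambda\in\F\setminus\{1,\dots,q\}\qquad\text{and}\qquad\zeta\in\F\setminus\{0\}.$$
There is a unique label $\Theta=(i,j,z_j,\gamma)$ with $\gamma(\lambda)=z_i$. The verifier sends $\Theta$ to Alice and Bob, and $(i,j,\lambda,\zeta)$ to Charlie. Note that Charlie can compute $\Theta$ from his own inputs.

Alice and Bob answer with elements $\pi_A$ and $\pi_B$ of the vector space $\Pi$ of all tuples
$$\pi=(F,w,\eta,\rho,H_1,H_2),$$
where $F$ is a univariate polynomial of degree at most $qD$, $w\in\F$, $\eta\in\F^{s-q-3}$, $\rho\in\F^s$ and $H_1,H_2\in\F^{s'}$. Charlie answers with two elements $\phi_A,\phi_B$ of $\Phi=\F\times\F\times\F^s\times\F^{s'}$.

For $\xi=(\mathbf t,\boldsymbol\sigma,\pi)\in\F^\ell\times\F^\ell\times\Pi$, define the linear maps
\begin{align*}
X(\xi)&=\big(t_i,t_j,w,F(1),\dots,F(q),\eta\big)\in\F^s,\\
\Lambda(\xi)&=\big(F(\lambda)-\sigma_i,\ w-\sigma_j,\ X(\xi)+\zeta\rho,\ \zeta H_1+\zeta^2H_2\big)\in\Phi.
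\end{align*}
Put $\xi_A=(\mathbf x,\mathbf a,\pi_A)$, $\xi_B=(\mathbf y,\mathbf b,\pi_B)$ and
$$\mathcal Y=\big\{(c_i,c_j,Y,\Psi_{z_j}(Y)):Y\in\F^s\big\}\subset\Phi.$$
The verifier accepts if both of the following tests are passed:
\begin{enumerate}
\item[(A)] $\phi_A=\Lambda(\xi_A)$ and $\phi_A+\phi_B\in\mathcal Y$.
\item[(B)] $\phi_B=\Lambda(\xi_B)$.
\end{enumerate}

The verifier runs in polynomial time, and we denote his game by $G$. Both $\Lambda$ and $\mathcal Y$ are determined by Charlie's inputs and earlier outputs. Hence test (A) involves only the words of Alice and Charlie, and test (B) only those of Bob and Charlie.

\medskip
\textbf{Completeness:}

\begin{proposition}\label{prop:yes}
If $\mathsf w\in L$, then $\omega_{\NS}(G)=1$.
\end{proposition}

\begin{proof}
We must define the strategy on all inputs, including the combinations which the verifier never asks. We proceed round by round, checking the hypothesis of Lemma \ref{lem:basic}(c).

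In round $3\le h\le\ell$, the provers output a uniformly random triple satisfying (\ref{eq:correct}), as in \cite{vD}. Any two of these outputs are uniform and independent, so the hypothesis holds. Since $\mathsf w\in L$, all the rounds $1,\dots,\ell$ are correct.

In the last round each prover has a label, which Alice and Bob receive and Charlie computes. Suppose first that the three labels are equal to $\Theta=(i,j,z,\gamma)$. We define a random element $\pi\in\Pi$ whose distribution depends only on $\Theta$ and $\mathbf t=\mathbf x+\mathbf y$. Put
$$F=f_{t_i}\circ\gamma,\qquad\qquad w=f_{t_j}(z).$$
Then $F(l)=f_{t_i}(\beta_l(z))$ for $l=1,\dots,q$. By Lemmas \ref{lem:arith}(c) and \ref{lem:quad}, we can fix $\eta$ such that $X=(t_i,t_j,w,F(1),\dots,F(q),\eta)$ satisfies $\Psi_z(X)=0$. We choose $\rho$ uniformly and define $H_1,H_2$ by the polynomial identity
$$\Psi_z(X+Z\rho)=ZH_1+Z^2H_2.$$
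Now choose $\pi_A\in\Pi$ uniformly and independently of $\rho$, and put
$$\pi_B=\pi-\pi_A,\qquad\phi_A=\Lambda(\xi_A),\qquad\phi_B=\Lambda(\xi_B).$$
We call this distribution of the outputs $\mu_{ABC}$.

Since $\Theta$ is Charlie's label, $z=z_j$ and $\gamma(\lambda)=z_i$. As rounds $i$ and $j$ are correct, it follows that $F(\lambda)-a_i-b_i=c_i$ and $w-a_j-b_j=c_j$. Therefore
$$\phi:=\phi_A+\phi_B=\Lambda(\xi_A+\xi_B)=(c_i,c_j,Y,\Psi_z(Y)),\qquad\text{where }Y=X+\zeta\rho.$$
So both tests are passed. Moreover, $\phi$ is uniform on $\mathcal Y$ because $\zeta\ne0$. Being a function of $\rho$, it is independent of $\pi_A$, and it is also independent of $\pi_B$. The marginals of $\mu_{ABC}$ are thus the following.
\begin{itemize}
\item $\mu_{AB}$: the pair $(\pi_A,\pi_B)$ is a uniformly random splitting of $\pi$ into two summands.
\item $\mu_{AC}$: the elements $\pi_A\in\Pi$ and $\phi\in\mathcal Y$ are uniform and independent, $\phi_A=\Lambda(\xi_A)$ and $\phi_B=\phi-\phi_A$. The distribution $\mu_{BC}$ is described symmetrically.
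\item $\mu_A$ and $\mu_B$ are uniform on $\Pi$.
\item $\mu_C$: the pair $(\phi_A,\phi_B)$ is a uniformly random splitting of a uniform element of $\mathcal Y$.
\end{itemize}
The last item uses that $\pi\mapsto\Lambda(0,0,\pi)$ maps $\Pi$ onto $\Phi$. This is seen by choosing $F$, $w$, $\rho$ and $H_1$ in turn.

The description of each $\mu_S$ mentions only the inputs and earlier outputs of the provers in $S$. It therefore defines $\mu_S$ whenever those provers have a common label, whatever the other labels are. In that case the descriptions also show that $\mu_{S'}$ is the marginal of $\mu_S$ for every $S'\subset S$.

For arbitrary inputs, we partition the provers into classes of equal labels. Each class $S$ answers according to $\mu_S$, independently of the other classes. The marginal on a set $S'$ of provers is then the product of the distributions $\mu_{S\cap S'}$. This product depends only on the inputs and earlier outputs of the provers in $S'$. By Lemma \ref{lem:basic}(c), the strategy is non-signalling. The verifier always produces three equal labels, so he accepts with probability one.
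\end{proof}

\textbf{Soundness:}

\begin{proposition}\label{prop:no}
If $\mathsf w\notin L$, then $\omega_{\NS}(G)\le1-\frac1{4\ell^2}$.
\end{proposition}

\begin{proof}
Let $P\in\NS$ be rejected with probability $\varepsilon$. We submit $P$ to an interrogator $\mathcal S$ who knows the polynomials $f_t$.

He keeps a pair $(i,j)$ such that $t_i<t_j$, round $i$ is correct and round $j$ is not. Initially $(i,j)=(1,2)$. He chooses the inputs $x_h$ and $z_h$ as the verifier does. For $3\le h\le\ell$, however, he chooses $y_h$ so that $t_h=x_h+y_h$ is the midpoint of $t_i$ and $t_j$. If round $h$ is correct he replaces $i$ by $h$, and otherwise he replaces $j$ by $h$. Since $T=2^{\ell-2}$, after round $\ell$,
\begin{equation}\label{eq:end}
\text{round $i$ is correct,\quad round $j$ is not,\quad $t_i<T$,\quad and $t_j$ is the successor of $t_i$.}
\end{equation}
In the last round he acts like the verifier, using this pair $(i,j)$. We divide the analysis into three steps.

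\emph{Step 1: against $\mathcal S$, each of the two tests fails with probability at most $\ell^2\varepsilon$.}

For fixed distinct $i',j'\in[\ell]$, let $\mathcal S_{i'j'}$ be the interrogator who acts like $\mathcal S$ in the first $\ell$ rounds, but always uses $(i',j')$ in the last one. By (\ref{eq:law}), a history in which the search ends with $(i',j')$ has the same probability for both interrogators. Hence
$$\mathbb P_{\mathcal S}[\text{(A) fails}]\le\sum_{i'\ne j'}\mathbb P_{\mathcal S_{i'j'}}[\text{(A) fails}].$$
The inputs which $\mathcal S_{i'j'}$ gives to Alice and Charlie depend only on his coins. They are distributed like those of the verifier conditioned on the pair $(i',j')$. By Lemma \ref{lem:basic}(a), the same is true of the complete words of Alice and Charlie, and these words determine test (A). So the sum is at most $\ell(\ell-1)\varepsilon$.

For test (B), we let $\mathcal S_{i'j'}$ choose $y_h$ uniformly and then choose $x_h$ so that $t_h$ is the midpoint. By (\ref{eq:law}) this does not change the distribution of the history. Now the inputs of Bob and Charlie depend only on the coins, and the same argument applies.

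\emph{Step 2: accidental agreements are unlikely.}

Write $\pi_A+\pi_B=(F,w,\eta,\rho,H_1,H_2)$ and $X=X(\xi_A+\xi_B)$. Let $\mathcal E$ be the event that at least one of the following holds:
\begin{align}
&F\ne f_{t_i}\circ\gamma\quad\text{and}\quad F(\lambda)=f_{t_i}(\gamma(\lambda)),\label{eq:bad1}\\
&\Psi_{z_j}(X)\ne0\quad\text{and}\quad\Psi_{z_j}(X+\zeta\rho)=\zeta H_1+\zeta^2H_2.\label{eq:bad2}
\end{align}
We claim that $\mathbb P_{\mathcal S}[\mathcal E]\le1/2$.

The search has $T$ possible courses $o\in\{0,1\}^{\ell-2}$, according to which of the rounds $3,\dots,\ell$ are correct. Each course determines $\mathbf t$ and the final pair $(i,j)$. Let $\mathcal S^o$ be the interrogator who uses these values whatever the provers answer. By (\ref{eq:law}), a history in which the search takes the course $o$ has the same probability for $\mathcal S$ and for $\mathcal S^o$. Hence
$$\mathbb P_{\mathcal S}[\mathcal E]\le\sum_o\mathbb P_{\mathcal S^o}[\mathcal E].$$

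Consider $\mathcal S^o$. Given $z_j$ and $\lambda$, the map $z_i\mapsto\gamma$ is a bijection from $\F^m$ onto the set of curves which are allowed in a label with the point $z_j$. This set does not depend on $\lambda$. Since $z_i$ is uniform, the pair $(\lambda,\zeta)$ is independent of all the inputs of Alice and Bob. By Lemma \ref{lem:basic}(a), it is then independent of their complete words, and hence of $(\Theta,\xi_A,\xi_B)$.

Fix these words. At most $qD$ values of $\lambda$ satisfy (\ref{eq:bad1}), since both polynomials have degree at most $qD$. At most two values of $\zeta$ satisfy (\ref{eq:bad2}), since some coordinate of the difference of the two sides is a polynomial in $\zeta$ of degree at most two with non-zero constant term. By Lemma \ref{lem:arith}(a),
$$\mathbb P_{\mathcal S}[\mathcal E]\le T\,\frac{qD+2}{|\F|-q}\le\frac12.$$

\emph{Step 3: against $\mathcal S$, some test fails unless $\mathcal E$ occurs.}

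Suppose that both tests are passed and $\mathcal E$ does not occur. Then $\Lambda(\xi_A+\xi_B)\in\mathcal Y$, which means that
$$F(\lambda)=a_i+b_i+c_i,\qquad w=a_j+b_j+c_j,\qquad\Psi_{z_j}(X+\zeta\rho)=\zeta H_1+\zeta^2H_2.$$
Round $i$ is correct, so $F(\lambda)=f_{t_i}(z_i)=f_{t_i}(\gamma(\lambda))$. As (\ref{eq:bad1}) does not hold, $F=f_{t_i}\circ\gamma$. In particular, $F(l)=f_{t_i}(\beta_l(z_j))$ for $l=1,\dots,q$. As (\ref{eq:bad2}) does not hold, $\Psi_{z_j}(X)=0$. Now Lemma \ref{lem:quad}, (\ref{eq:end}) and Lemma \ref{lem:arith}(c) give
$$a_j+b_j+c_j=w=\Gamma\big(t_i,z_j,F(1),\dots,F(q)\big)=f_{t_j}(z_j).$$
So round $j$ is correct, which contradicts (\ref{eq:end}).

The three steps together give $1\le2\ell^2\varepsilon+1/2$. Hence $\varepsilon\ge1/(4\ell^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Using polynomially many fair coins, the verifier can make valid choices within statistical distance $1/(8\ell^2)$ of the uniform ones. This preserves Proposition \ref{prop:yes}, and leaves a rejection probability of at least $1/(8\ell^2)$ in Proposition \ref{prop:no}. We let him run the protocol $8\ell^2n$ times in sequence, with independent coins, and accept if all the runs accept. All his questions can be chosen in advance.

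If $\mathsf w\in L$, the provers repeat the strategy of Proposition \ref{prop:yes}. The resulting strategy is non-signalling by Lemma \ref{lem:basic}(c), and it is always accepted. If $\mathsf w\notin L$, Lemma \ref{lem:basic}(b) shows that each run rejects with probability at least $1/(8\ell^2)$, conditioned on the preceding runs. The value is therefore at most
$$\Big(1-\frac1{8\ell^2}\Big)^{8\ell^2n}\le2^{-n}.$$

This proves that $\EXP\subseteq\MIP(3,\poly)$. Additional provers can be given fixed inputs and ignored. Conversely, (\ref{eq:harm}) expresses $\omega_{\NS}(G)$ as a linear program of size $2^{\poly(n)}$, so $\MIP(k,\poly)\subseteq\EXP$.
\end{proof}

\begin{remark}
The tests involve only the Alice--Charlie and the Bob--Charlie marginals of the strategy. In Proposition \ref{prop:yes} these two marginals are described without reference to the polynomials $f_t$, and the descriptions make sense for every instance $\mathsf w$. Deciding whether they have a common non-signalling extension is therefore $\EXP$-hard. This is the phenomenon of Remark \ref{rem:anti}, which Proposition \ref{prop:complete} excludes for two provers.
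\end{remark}

\end{document}
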